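\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Planted clique conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\operatorname{\mathbb E}}
\renewcommand{\P}{\operatorname{\mathbb P}}
\newcommand{\fdp}{\mathrm{FDP}}
\newcommand{\tpp}{\mathrm{TPP}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\wk}{\mathrm{wk}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tX}{\widetilde X}
\newcommand{\ty}{\widetilde y}

\title{Stable and Efficient Variable Selection\\ Cannot Avoid False Discoveries}
\author{Claude}
\date{Autonomous unpublished manuscript}

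\begin{document}
\maketitle

\begin{abstract}
Su, Bogdan and Cand\`es showed that under linear sparsity and independent Gaussian regressors, the Lasso must trade power against false discoveries while best subset selection need not. They called for a method that is both efficient and accurate. We prove that if the planted clique conjecture holds, no stable method of this kind exists. When the fraction $k/p$ of signals is a small constant, we find an explicit power $u^\star$ that can be reached quickly with almost no false discoveries, and that cannot be exceeded efficiently unless almost all discoveries are false. This holds even without noise. For effects of equal size, $2(1+1/\mathrm{SNR})\,k\log(p/k)$ observations are necessary and sufficient. Stability means tolerating an arbitrarily small perturbation of the data. For noisy data it can be replaced by success with exponentially high probability. How small $k/p$ must be depends on the exponent of the running time, and if $k/p\to0$ with $k\ge\sqrt p$, all polynomial running times are covered. The proof sorts the vertices of a random graph by their degrees and uses the resulting blocks to simulate a hidden Brownian bridge.
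\end{abstract}

\section{Introduction}

Methods for deciding which regressors affect a response come in two kinds. The Lasso, marginal screening and approximate message passing (AMP) are fast. Best subset selection is slow, but it is the benchmark that the fast methods try to imitate. One would like to know whether the imitation can ever be perfect.

The cleanest setting for this question is the linear model
\[
y=X\beta+z,
\]
where the $n\times p$ design $X$ has independent Gaussian entries, $z$ is Gaussian noise, and about $k$ coefficients are nonzero. Su, Bogdan and Cand\`es \cite{SBC} studied the regime of linear sparsity, in which $k$, $n$ and $p$ are proportional. They proved that high power forces false discoveries on the Lasso path, however strong the effects. They also proved that $\ell_0$-penalized least squares selects strong effects of equal size almost perfectly as soon as $n/k>1$. Their paper ends by pointing to the need for an efficient method with good selection properties in this regime.

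The gap to be closed is wide. For strong effects of equal size and small $k/p$, the known efficient methods that tolerate noise need about $2k\log(p/k)$ observations, which is the Donoho--Tanner threshold \cite{DT}. This barrier is conjectured to be computational \cite{GZ,CM}. The evidence has so far come from lower bounds against particular families of algorithms.

This paper derives the barrier, with its exact constant, from the planted clique conjecture for ordinary graphs. We make no assumption on how a procedure works. We ask only that it be efficient and that its success survive a small perturbation of the data. For every distribution of effect sizes and every noise level, we compute the largest power that such a procedure can reach, in the limit of a small fraction of signals, before false discoveries take over.

\section{The Computational Trade-off Diagram}

\subsection{Linear sparsity and the working model}

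As in \cite{SBC}, $X$ has i.i.d.\ $\cN(0,1/n)$ entries and $z$ has i.i.d.\ $\cN(0,\sigma^2)$ entries. Each $\beta_j$ is zero with probability $1-\epsilon$ and otherwise is a copy of a nonzero random variable $\Pi^\star$. All these variables are independent. We normalize $\E(\Pi^\star)^2=1$ and put
\[
k=\epsilon p,\qquad \ell=\log(1/\epsilon),\qquad n=\lceil 2\gamma k\ell\rceil,\qquad \sigma^2=\nu k/n .
\]
The law of $\Pi^\star$ and the constants $\gamma>0$ and $\nu\ge0$ are fixed throughout. Thus $\gamma$ is the sample size in units of $2k\log(p/k)$, and $\nu=\E\|z\|^2/\E\|X\beta\|^2$ is the reciprocal of the signal-to-noise ratio.

\paragraph{Sparsity.} Our main interest is in a fixed $\epsilon$ with $p\to\infty$. All statements and proofs also allow $\epsilon$ to depend on $p$, provided $\epsilon\ge p^{-1/2}$.

\paragraph{Procedures.} A \emph{procedure of cost $p^D$} is a randomized Boolean circuit of size at most $p^D$. It reads binary digits of the data and returns a list of subsets of $\{1,\dots,p\}$, called its \emph{path}. It may depend on all the parameters of the model. Every polynomial-time algorithm is such a procedure for some $D$.

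\paragraph{Stability.} A pair $(\tX,\ty)$ is an \emph{$\eta$-perturbation} of the data if
\[
\|\tX-X\|_F\le\eta,\qquad \|\ty-y\|\le\eta\sqrt k .
\]
Here $\|\cdot\|_F$ is the Frobenius norm, and $\|\cdot\|$ is the Euclidean or operator norm. Since $\|X\|_F\approx\sqrt p$, the entries of the design change by a relative amount $\eta/\sqrt p$ in root mean square. This is the size of the error made by keeping about $\frac12\log_2p$ significant bits. The response changes by a relative amount of at most about $\eta$.

\paragraph{Hardness.} Consider testing the random graph $G(N,1/2)$ against the same graph with a clique added on a uniformly random set of $\kappa$ vertices. The \emph{advantage} of a test is its power minus its level. We assume the following standard conjecture (see \cite{BBH,BB}), stated for circuits.

\begin{conjecture}
If $\kappa=o(\sqrt N)$, every sequence of randomized circuits of size polynomial in $N$ has advantage tending to zero.
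\end{conjecture}

\subsection{Main result}

Let $S$ be the support of $\beta$. The true positive proportion and the false discovery proportion of a selected set $\widehat S$ are
\[
\tpp=\frac{|\widehat S\cap S|}{|S|\vee1},\qquad \fdp=\frac{|\widehat S\setminus S|}{|\widehat S|\vee1}.
\]

\begin{theorem}\label{thm:main}
Let $u^\star$ be the function defined in \eqref{eq:ustar}, and fix $\eta\in(0,1)$ and $D\ge1$. There are constants $\epsilon_0,\eta'>0$ such that the following hold for $\epsilon\le\epsilon_0$ and all large $p$.
\begin{enumerate}
\item[(a)] Assume the planted clique conjecture. With or \textbf{without noise}, there is a random $\eta$-perturbation of the data on which \textbf{every procedure} of cost $p^D$ obeys, with probability at least $1-\eta$,
\begin{equation}\label{eq:fail}
\text{each set on the path has}\quad \tpp\le u^\star(\gamma+\eta)+\eta\quad\text{or}\quad \fdp\ge1-\eta .
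\end{equation}
\item[(b)] The boundary is \textbf{tight}. With probability at least $1-\eta$, and simultaneously on all $\eta'$-perturbations, a bounded number of hard thresholding steps returns a set with
\[
\tpp\ge u^\star(\gamma)-\eta\quad\text{and}\quad\fdp\le\eta .
\]
\end{enumerate}
\end{theorem}

Part (a) covers the whole path, so no choice of tuning parameter helps, even one made with knowledge of $\beta$. It applies to perturbations of any positive size, in particular to the size tolerated in part (b).

Some form of stability is necessary in (a). For noiseless data and effects of equal size, lattice basis reduction recovers $\beta$ in polynomial time from exponentially precise inputs \cite{LLL}. For noisy data the theorem has a version with no perturbation. It concerns guarantees that hold with probability $1-e^{-cn}$, the usual form in compressed sensing.

\begin{corollary}\label{cor:exact}
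Assume the planted clique conjecture. Let $\nu>0$, and fix $c>0$, $\eta\in(0,1)$ and $D\ge1$. For all small enough $\epsilon$ and all large $p$, every procedure of cost $p^D$ run on the exact data $(X,y)$ satisfies
\[
\P\big(\eqref{eq:fail}\text{ holds}\mid\beta\big)\ge e^{-cn}
\]
for a set of $\beta$ of probability at least $1-\eta$.
\end{corollary}

In contrast, the method of part (b) does succeed with conditional probability $1-e^{-cn}$ for most $\beta$, with $c>0$ independent of $\epsilon$; see Appendix~\ref{app:cor}.

\begin{remark}
The constant $\epsilon_0$ depends on $D$. If $\epsilon\to0$, however slowly, then eventually $\epsilon\le\epsilon_0$ for each $D$. In that case the lower bounds apply to all polynomial-time algorithms.
\end{remark}

\subsection{The boundary $u^\star$}

Let $F(a)=\nu+\E[(\Pi^\star)^2\,\one\{|\Pi^\star|\le a\}]$, and define
\begin{equation}\label{eq:ustar}
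a^\star(\gamma)=\max\{a\ge0:\ \gamma a^2\le F(a)\},\qquad u^\star(\gamma)=\P\big(|\Pi^\star|>a^\star(\gamma)\big).
\end{equation}
The maximum exists because $F$ is bounded and nondecreasing. The function $u^\star$ is nondecreasing, so the two parts of Theorem~\ref{thm:main} match as $\eta\to0$ for all but countably many $\gamma$.

To read the formula, suppose that all effects larger than $a$ have been found and subtracted. The remaining effects and the noise give each marginal statistic a variance of about $F(a)/(2\gamma\ell)$. An effect stands out from the null variables if it exceeds $\sqrt{2\ell}$ standard deviations. Progress therefore stops once $\gamma a^2\le F(a)$. Thresholds of this kind appear in Takeuchi's analysis of AMP under sublinear sparsity \cite{Tak}. The new statement is that nothing efficient and stable does better.

\subsection{Illustration}

For effects of equal size, $\Pi^\star=1$, we get $u^\star=0$ when $\gamma\le1+\nu$ and $u^\star=1$ otherwise. The critical sample size is
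\[
n=2(1+\nu)\,k\log(p/k).
\]
Above it, one thresholding of the marginal statistics $X^\top y$ selects almost perfectly. Below it, any set found efficiently and stably that contains one percent of the signals consists of at least $99$ percent null variables, once $\epsilon$ is small enough.

For a second example, let $\nu=0$, and let $(\Pi^\star)^2$ equal $5$ with probability $1/10$ and $5/9$ otherwise. Then $u^\star=0$ for $\gamma\le1/5$, $u^\star=1/10$ for $1/5<\gamma\le9/10$, and $u^\star=1$ for $\gamma>9/10$.

\subsection{Technical novelties and comparisons with other works}

For independent Gaussian designs, earlier lower bounds restrict the algorithm. They treat the Lasso \cite{SBC}, convex penalties \cite{CM}, first order methods \cite{CMW}, local search \cite{GZ}, and low-degree tests \cite{FP,AV}. For the related spiked Wigner model, AMP has recently been shown to be optimal among polynomials of sublinear degree \cite{FJSW}. These results are unconditional, and some are exact at every $\epsilon$. Ours is conditional, but it applies to algorithms of any form.

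Earlier reductions to sparse regression use badly conditioned or correlated designs \cite{ZWJ,GVV,BDT,KKMR,LMW}, or corrupted or mixed samples \cite{BB}. The result of \cite{GVV} for essentially isotropic designs concerns a regime in which $\beta$ is not identifiable. We know of no earlier published reduction that establishes the $k\log(p/k)$ barrier for independent Gaussian designs, or any computational barrier for them under linear sparsity.

The use of planted clique in statistics goes back to \cite{BR,MW}. The work closest to ours in technique is that of Brennan and Bresler \cite{BB}. They produce Gaussian data with reduced variance along a hidden sparse direction by inverting Wishart matrices, but the reduction in variance tends to zero. Regression with strong effects requires removing almost all of the variance; hardness assumptions of that strength are taken as a starting point in \cite{BDT,KKMR}. We remove it by simulating a Cholesky factor one block at a time. This needs very unbalanced planted bicliques, whose hardness is a separate conjecture in \cite{BB}. We extract the ones we need from an ordinary planted clique instance.

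Several ingredients are borrowed. Filtering vertices by degree is a classical way to \emph{find} cliques \cite{Kuc,DGP}. Our map from edges to Gaussians is a variant of the rejection kernels of \cite{MW,BBH}. Conditioning a Gaussian design on the response is standard in AMP theory \cite{BM}. The method in part (b) is a form of iterative hard thresholding \cite{BD}.

\section{What Does Efficiency Cost?}

\subsection{Performance of $\ell_0$ methods}

The obstacle in Theorem~\ref{thm:main}(a) is computational, since exhaustive search is stable and ignores the boundary.

\begin{theorem}\label{thm:l0}
Fix $\Pi^\star$, $\gamma>0$ and $\eta\in(0,1)$. There are $\nu_0,\eta',\epsilon_0>0$ such that the following holds for $\nu\le\nu_0$ and $\epsilon\le\epsilon_0$, with probability tending to one. On every $\eta'$-perturbation, any minimizer of $\|\ty-\tX b\|$ among vectors with at most $(1+\eta/4)k$ nonzero entries has a support with $\tpp\ge1-\eta$ and $\fdp\le\eta$.
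\end{theorem}

Take strong effects of equal size and any $\gamma<1$, however small. On the same perturbed data, best subset selection is almost perfect and every procedure of cost $p^D$ is almost useless.

\subsection{Some heuristic explanation}

This subsection is informal and is not used in the proofs.

Rotate the observations so that $y$ points along the first axis. The first row of the design then holds the marginal statistics, a noisy copy of $\beta$. Below the boundary this copy singles out almost none of the signals, so we can generate it first and hide a support that is consistent with it. The other rows are Gaussian vectors that are nearly orthogonal to $\beta$. We must generate these without knowing $\beta$.

Split the variables into $L$ groups, and consider the contributions of the groups to the inner product of a row with $\beta$. Their total must be small, so their partial sums should behave like a Brownian bridge. A bridge is a random walk in which each step receives a correction that is linear in the earlier steps. It is thus enough to read the hidden component of one group and add a multiple of it to the hidden component of a later group.

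Multiplying by a block of the adjacency matrix does this. Suppose the block leads from $N_1$ vertices to $N_2$ vertices, of which $\kappa_1$ and $\kappa_2$ are in the clique. The squared ratio of signal to noise in the product is about $\kappa_1\kappa_2/N_1$. For a clique of size $\lambda\sqrt N$ and blocks chosen blindly, this is at most $\lambda^2$, which is too small. But clique vertices have slightly larger degrees. Far in the tail of the degree distribution, their density $\kappa_1/N_1$ exceeds $\kappa/N$ by any constant factor we like. Such a block is too small to reveal the clique, yet it sends a strong signal to every larger block. Signals travel in one direction only, and that is all a bridge needs.

\section{Discussion}

Under the planted clique conjecture, the contrast found in \cite{SBC} between the Lasso and $\ell_0$ selection extends to all stable and efficient methods. The theorem does not prove the full conjecture that Bayes-optimal AMP is the best polynomial-time method \cite{CM}. It falls short in two ways.

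First, $\epsilon_0$ depends on the exponent $D$ and is extremely small. The reduction uses cliques of size $\lambda\sqrt N$ with $\lambda$ constant, and these can be found in time $N^{O(\log(1/\lambda))}$ \cite{AKS}. A superpolynomial bound at one fixed $\epsilon$, or the exact curve at moderate $\epsilon$, will need another idea.

Second, for noisy data we do not exclude a procedure that succeeds with probability tending to one, but not exponentially fast, and that breaks under small perturbations. Excluding it by our approach would require a simulation that is accurate in total variation.

\appendix

\section{Road Map to the Proofs}\label{app:map}

The proof of Theorem~\ref{thm:main}(a) has three steps.
\begin{enumerate}
\item From a graph, extract nearly Gaussian matrices that carry strong signals between blocks of vertices (Appendix~\ref{app:graph}).
\item Use them to compute a pair $(\tX,\ty)$. When a clique is planted, couple this pair with an exact regression instance whose support encodes the clique (Appendix~\ref{app:reg}).
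\item Turn any set that violates \eqref{eq:fail} into evidence of the clique (Appendix~\ref{app:main}).
\end{enumerate}

\paragraph{Constants.} Put $a=a^\star(\gamma+\eta)$ and $v=\E[(\Pi^\star)^2\one\{|\Pi^\star|\le a\}]$, so that
\begin{equation}\label{eq:below}
(\gamma+\eta)a^2\le v+\nu .
\end{equation}
If $v=0$, then $u^\star(\gamma+\eta)=1$ and (a) is trivial. So assume $v>0$. With $C_0$ the absolute constant of Lemma~\ref{lm:support}, set
\begin{gather*}
\zeta=\frac\eta7,\qquad L=\lceil\zeta^{-6}\rceil,\qquad C_1=\frac{C_0a^2L}{v},\qquad \mu=\frac{\zeta}{L^2C_1},\\
\Gamma=\Big(\frac{3LC_1}{\mu\zeta}\Big)^2,\qquad \omega=\min\Big\{\frac{\eta^3}{32},\ \frac{v\zeta^2}{16a^2L^5}\Big\}.
\end{gather*}
The clique has size $\kappa=\lfloor\lambda\sqrt N\rfloor$. The constant $\lambda$ comes from the next lemma, applied with $D'$ equal to $2D$ plus a large absolute constant. We choose $\epsilon_0$ last. ``With high probability'' means with probability tending to one as $p\to\infty$.

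\begin{lemma}\label{lm:pc}
Assume the planted clique conjecture. For all $D'$ and $\eta>0$ there is $\lambda>0$ such that, for all large $N$, every randomized circuit of size $N^{D'}$ has advantage at most $\eta/2$ against cliques of size $\lfloor\lambda\sqrt N\rfloor$.
\end{lemma}
\begin{proof}
Otherwise there are sizes $N^{(1)}<N^{(2)}<\cdots$ such that at $N=N^{(i)}$ some such circuit has advantage above $\eta/2$ against cliques of size $\lfloor\sqrt N/i\rfloor$. Taking $\kappa=0$ for all other $N$ gives a sequence $\kappa=o(\sqrt N)$ that contradicts the conjecture.
\end{proof}

\paragraph{Tools.} We use the following facts.
\begin{itemize}
\item[(F1)] A $d_1\times d_2$ standard Gaussian matrix has norm at most $\sqrt{d_1}+\sqrt{d_2}+t$ with probability at least $1-2e^{-t^2/2}$ \cite{Ver}.
\item[(F2)] Let a $d_1\times d_2$ matrix have independent centered entries bounded by $1$. Suppose their variances sum to at most $s^2$ in each row and each column. Then its norm exceeds $C(s+t)$ with probability at most $(d_1+d_2)e^{-t^2}$, where $C$ is absolute. This is \cite[Corollary 3.12 and Remark 3.13]{BvH} applied to the symmetric dilation.
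\item[(F3)] Any law $Q$ on $\R$ can be coupled with $\cN(\mu,1)$ with mean squared difference at most $2\,\mathrm{KL}(Q\,\|\,\cN(\mu,1))$ \cite{Tal}.
\item[(F4)] If $\Xi$ is a $p\times n$ standard Gaussian matrix independent of $H$, then $\|H\Xi\|_F=(1+o_{\P}(1))\sqrt n\,\|H\|_F$. Indeed, given $H$, the square has mean $n\|H\|_F^2$ and variance at most $2n\|H\|_F^4$.
\end{itemize}
We also need the law of the design given the response. Write $\hat w=w/\|w\|$.

\begin{lemma}\label{lm:cond}
Fix $b\in\R^p$ with $\tau_b^2:=\|b\|^2/n+\sigma^2>0$, and let $\Sigma_b=I-bb^\top/(n\tau_b^2)$. Let $w\in\R^n$ and $\xi\in\R^p$ be standard Gaussian, and let $\Psi$ have $n$ i.i.d.\ $\cN(0,\Sigma_b)$ columns, all independent. Define $X$ by
\begin{equation}\label{eq:cond}
\sqrt n\,X^\top=\Psi(I-\hat w\hat w^\top)+\Big(\Sigma_b^{1/2}\xi+\frac{\|w\|}{\sqrt n\,\tau_b}\,b\Big)\hat w^\top .
\end{equation}
Then $X$ has i.i.d.\ $\cN(0,1/n)$ entries, and $\tau_bw-Xb$ is $\cN(0,\sigma^2I)$ and independent of $X$.
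\end{lemma}
\begin{proof}
Given $w$, the matrix $\Psi(I-\hat w\hat w^\top)+\Sigma_b^{1/2}\xi\hat w^\top$ has the law of $\Psi$, by rotation invariance. So the $i$th row of $\sqrt nX$ is $\psi_i+w_ib/(\sqrt n\tau_b)$, with $\psi_i$ i.i.d.\ $\cN(0,\Sigma_b)$ and independent of $w$. This Gaussian vector has covariance $I$. Its covariance with $\tau_bw_i$ is $b/\sqrt n$, and $\tau_bw_i$ has variance $\tau_b^2$. These are the covariances of the regression model.
\end{proof}

\section{Strong Signals from a Small Clique}\label{app:graph}

Let $N$ be even. Let $A$ be the adjacency matrix, with entries $+1$ for edges, $-1$ for non-edges, and zero diagonal. The constructions below are defined for every graph. They are analyzed when a clique $\cK$ of size $\kappa$ has been planted.

\begin{lemma}\label{lm:blocks}
There are constants $P_r,Q_r>0$ for $1\le r\le L$, depending only on $\lambda,L,\Gamma$, with the following property. From the edges between the two halves of the vertex set, one can compute disjoint subsets $U_1,\dots,U_L$ of the first half such that, with $N_r=P_rN/2$ and $\kappa_r=Q_r\kappa/2$,
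\[
|U_r|/N_r\to1\quad\text{and}\quad|U_r\cap\cK|/\kappa_r\to1\quad\text{in probability}.
\]
Moreover, for all large $N$,
\begin{equation}\label{eq:gain}
\kappa_r\kappa_s\ge2\Gamma N_r\qquad\text{whenever } r<s .
\end{equation}
\end{lemma}
\begin{proof}
Give each vertex $i\le N/2$ the score $(N/2)^{-1/2}\sum_{i'>N/2}A_{ii'}$. Each half contains $(1+o_{\P}(1))\kappa/2$ clique vertices. Given $\cK$, the scores are independent. By the central limit theorem, their laws tend to $\cN(0,1)$ for $i\notin\cK$ and to $\cN(\lambda_0,1)$ for $i\in\cK$, where $\lambda_0=\lambda/\sqrt2$.

Let $U_r$ be the set of vertices with scores in $[x_r,x_r+1)$. Let $P_r$ and $Q_r$ be the masses of this interval under the two limit laws. The two limits in the lemma follow from the law of large numbers. The likelihood ratio is increasing, so
\[
Q_r/P_r\ge\exp(\lambda_0x_r-\lambda_0^2/2).
\]
Set $x_L=0$. For $r=L-1,\dots,1$ in turn, take $x_r\ge x_{r+1}+1$ so large that $\lambda^2Q_sQ_r/(2P_r)\ge3\Gamma$ for all $s>r$. The left side is the limit of $\kappa_r\kappa_s/N_r$, which proves \eqref{eq:gain}.
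\end{proof}

From now on we take $N=2\lceil2n/\min_rP_r\rceil$. Then $N\le C_2k\ell$ with $C_2$ independent of $\epsilon$, and with high probability
\begin{equation}\label{eq:sizes}
n\le|U_r|\le2N_r\qquad\text{for all } r.
\end{equation}
Let $\one_r\in\R^{U_r}$ be the indicator of $U_r\cap\cK$.

\begin{lemma}\label{lm:gauss}
One can compute random matrices $Y_{sr}\in\R^{U_s\times U_r}$, for $r<s$, which admit a decomposition
\[
Y_{sr}=\mu\,\one_s\one_r^\top+W_{sr}+\Delta_{sr}.
\]
Given $\cK$ and the blocks, all entries of all the $W_{sr}$ are i.i.d.\ $\cN(0,1)$. With high probability, $\|\Delta_{sr}\|_F\le\mu^2\sqrt{\kappa_r\kappa_s}$ for all $r<s$.
\end{lemma}
\begin{proof}
For each $(i,i')\in U_s\times U_r$, draw a fresh $g\sim\cN(0,1)$. Output $g$ with probability $(1+A_{ii'}\tanh\mu g)/2$, and $-g$ otherwise. Given $A$, the output has density $\phi(x)(1+A_{ii'}\tanh\mu x)$, where $\phi$ is the standard normal density.

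These edges were not used to form the blocks. So given $\cK$ and the blocks, the outputs are independent. They are exactly $\cN(0,1)$ unless both vertices lie in $\cK$. In that case their law $Q$ has density $\phi(x)e^{\mu x}/\cosh\mu x$. Even functions have the same mean under $Q$ as under $\phi$, and $\log\cosh t\ge t^2/2-t^4/12$. Hence
\[
\mathrm{KL}\big(Q\,\|\,\cN(\mu,1)\big)=\mu^2/2-\E\log\cosh\mu g\le\mu^4/4 .
\]
By (F3), each such entry equals $\mu$ plus a standard Gaussian plus an error with second moment at most $\mu^4/2$. Use this coupling independently across entries, and apply the law of large numbers to the squared errors.
\end{proof}

\section{From the Graph to a Regression}\label{app:reg}

\subsection{The coefficients}

Write $\beta_j=M_jB_j$, where $M_j$ is a copy of $\Pi^\star$ and $B_j$ is an independent Bernoulli$(\epsilon)$ variable. Call $j$ \emph{weak} if $|M_j|\le a$, and \emph{strong} otherwise. Split $\beta=\beta^\wk+\beta^\st$ accordingly. Let $\alpha_j=M_j\one\{j\text{ weak}\}$ and $B^\wk_j=B_j\one\{j\text{ weak}\}$. Put
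\begin{equation}\label{eq:h}
\tau^2=(v+\nu)k/n,\qquad h=\beta^\wk/\tau+\xi,
\end{equation}
where $\xi$ is an independent standard Gaussian vector. The vector $h$ will play the role of the marginal statistics.

The reduction samples $(M,B,h)$ and then \emph{discards} $B_j$ for all weak $j$. Given what remains, the $B_j^\wk$ are independent Bernoulli$(\pi_j)$ variables. Here $\pi_j=0$ for strong $j$, and for weak $j$
\[
\frac{\pi_j}{1-\pi_j}=\frac{\epsilon}{1-\epsilon}\exp\Big(\frac{\alpha_jh_j}{\tau}-\frac{\alpha_j^2}{2\tau^2}\Big).
\]
Let $\rho=\ell^{-2}$ and $\bar\pi_j=\pi_j\one\{\pi_j\le\rho\}$. Partition $\{1,\dots,p\}$ into fixed sets $J_1,\dots,J_L$ whose sizes differ by at most one. The reduction draws matrices $V_r\in\R^{p\times U_r}$ with independent entries
\[
(V_r)_{ji}=\mathrm{Bernoulli}(\bar\pi_j/\kappa_r)-\bar\pi_j/\kappa_r\quad(j\in J_r),\qquad (V_r)_{ji}=0\quad(j\notin J_r).
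\]
Thus each vertex is assigned a random set of variables. The next lemma redefines the discarded part of the support so that it nearly equals the union of the sets assigned to the clique.

\begin{lemma}\label{lm:support}
The discarded $B_j$ can be redefined, using $\cK$, the blocks, $\pi$, the $V_r$ and fresh randomness, so that $(M,B,h)$ has its original law and the following holds. If $\epsilon_0$ is small enough, then with probability at least $1-\omega-o(1)$,
\begin{equation}\label{eq:support}
\|V_r\|^2\le C_0k/\kappa_r\ \text{ for all } r,\qquad\Big\|\sum_rV_r\one_r-B^\wk\Big\|^2\le\omega k .
\end{equation}
Here $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
\emph{The norms.} The variances in a row of $V_r$ sum to at most $N\rho/\kappa_r\le C_2k/(\ell\kappa_r)$. This is at most $k/\kappa_r$ for small $\epsilon_0$. The $\pi_j$ are i.i.d.\ in $[0,1]$ with mean at most $\epsilon$, so with high probability the variances in a column sum to at most $2k/\kappa_r$. Also $k/\kappa_r$ is at least a constant times $\sqrt{k/\ell}$, which is much larger than $\log p$. The first bound follows from (F2) with $s^2=t^2=2k/\kappa_r$.

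\emph{The truncation.} By \eqref{eq:below}, for large $p$,
\[
\frac{\alpha_j^2}{\tau^2}\le\frac{n}{(\gamma+\eta)k}\le2(1-c)\ell,\qquad c=\frac{\eta}{2(\gamma+\eta)}.
\]
So $B_j^\wk=1$ implies $\pi_j\le2\exp(-c\ell+\sqrt{2\ell}\,|\xi_j|)$. Therefore
\begin{equation}\label{eq:trunc}
\E[\pi_j-\bar\pi_j]=\P(B_j^\wk=1,\ \pi_j>\rho)\le\epsilon\,q(\ell),\qquad q(\ell):=\P\Big(|\xi_j|>\frac{c\ell-\log(2\ell^2)}{\sqrt{2\ell}}\Big),
\end{equation}
and $q(\ell)\to0$ as $\ell\to\infty$. This is the only place where the value of the boundary is used.

\emph{The coupling.} Condition on $\cK$, the blocks, $M$, $h$ and $\beta^\st$. For $j\in J_r$ we have $(V_r\one_r)_j=T_j-t_j$, where the $T_j$ are independent binomial variables with means $t_j=\bar\pi_j|U_r\cap\cK|/\kappa_r$. They satisfy
\[
\E(T_j-\one\{T_j\ge1\})^2\le\E T_j(T_j-1)\le t_j^2,\qquad|\P(T_j\ge1)-t_j|\le t_j^2/2 .
\]
Independently for each $j$, let $B_j^\wk$ be a Bernoulli$(\pi_j)$ variable maximally coupled with $\one\{T_j\ge1\}$. This restores the law of $(M,B,h)$, and it gives
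\[
\E(T_j-t_j-B_j^\wk)^2\le3\big(t_j^2+t_j^2+|\pi_j-t_j|+t_j^2/2\big)\le3|\pi_j-t_j|+8t_j^2 .
\]
With high probability, all the ratios $|U_r\cap\cK|/\kappa_r$ are within $\omega^2/6$ of one. On that event the right side is at most $3(\pi_j-\bar\pi_j)+(\omega^2/2+32\rho)\pi_j$. By \eqref{eq:trunc}, the sum of these bounds over $j$ has expectation at most $(3q(\ell)+\omega^2/2+32\rho)k$. For small $\epsilon_0$ this is at most $\omega^2k$. Markov's inequality gives the second bound.
\end{proof}

From here on, $B$ and $\beta$ denote the redefined variables, and $\xi=h-\beta^\wk/\tau$. By the lemma, $\xi$ is standard Gaussian and independent of $\beta$.

\subsection{The design and the response}

We first record the Cholesky factor of a discrete bridge. Let
\[
\theta=\frac{v}{v+\nu},\qquad R=\frac{(1+\zeta^2)L}{\theta},\qquad R_r=R-r+1\ge\zeta^2L+1 .
\]
Let $\Lambda$ be the lower triangular $L\times L$ matrix with
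\[
\Lambda_{rr}=\sqrt{1-1/R_r},\qquad\Lambda_{sr}=c_r:=-\frac1{\sqrt{R_r(R_r-1)}}\quad(s>r).
\]
With $\one$ the all-ones vector, we have
\begin{equation}\label{eq:chol}
\Lambda\Lambda^\top=I-\frac{\one\one^\top}{R},\qquad|c_r|\le1,\qquad\sum_r(1-\Lambda_{rr})^2\le\sum_rR_r^{-2}\le\frac1{\zeta^4L}\le\zeta^2 .
\end{equation}
The identity follows by induction on the dimension. The first column is checked directly, and the Schur complement of the first entry of $I-\one\one^\top/R$ is $I-\one\one^\top/(R-1)$.

Let $m=vk/L$, $\vartheta=\sqrt{1-\zeta^2}$ and $G_r=\operatorname{diag}(\alpha)V_r$. The reduction draws standard Gaussian $\Xi\in\R^{p\times n}$ and $w\in\R^n$. It then knows the linear map
\[
\mathcal L(Y)=\vartheta\sum_{r<s}\frac{c_r}{\mu m}\,G_sY_{sr}G_r^\top\Xi\ \in\R^{p\times n}
\]
of the family $Y=(Y_{sr})$. Let $\mathcal C=\mathcal L\mathcal L^*$, which is the covariance operator of $\mathcal L$ applied to standard Gaussian input. If $\|\mathcal C\|\le\zeta^2$, the reduction draws a centered Gaussian matrix $Z'$ with covariance $\zeta^2I-\mathcal C$. Otherwise it sets $Z'=0$. Its output is
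\begin{equation}\label{eq:output}
\widetilde\Psi=\vartheta\,\Xi+\mathcal L(Y)+Z',\qquad\sqrt n\,\tX^\top=\widetilde\Psi(I-\hat w\hat w^\top)+h\hat w^\top,\qquad\ty=\tX\beta^\st+\tau w .
\end{equation}
This computation uses neither $\cK$ nor $\beta^\wk$.

\begin{lemma}\label{lm:couple}
One can define $(X,y)$ so that $(X,\beta,y)$ follows the working model exactly and, with probability at least $1-\omega-o(1)$, \eqref{eq:support} holds and $(\tX,\ty)$ is a $6\zeta$-perturbation of $(X,y)$.
\end{lemma}
\begin{proof}
All estimates below are made on the event \eqref{eq:support}, after discarding events of probability $o(1)$. On that event,
\begin{equation}\label{eq:G}
\|G_r\|^2\le a^2C_0k/\kappa_r=C_1m/\kappa_r .
\end{equation}

\emph{Step 1: the noise of the graph becomes white.} The matrix $G_r$ has rank at most $|U_r|$ and is independent of $\Xi$. So (F1) and \eqref{eq:sizes} give $\|G_r^\top\Xi\|\le3\sqrt{|U_r|}\,\|G_r\|$. The covariance of $G_sW_{sr}G_r^\top\Xi$, as a function of $W_{sr}$, is the Kronecker product of $G_sG_s^\top$ and $\Xi^\top G_rG_r^\top\Xi$. By \eqref{eq:G}, \eqref{eq:sizes} and \eqref{eq:gain},
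\[
\|\mathcal C\|\le\sum_{r<s}\frac{9C_1^2|U_r|}{\mu^2\kappa_r\kappa_s}\le\frac{9L^2C_1^2}{2\mu^2\Gamma}=\frac{\zeta^2}2 .
\]
Define $Z=(\mathcal L(W)+Z')/\zeta$ when $\|\mathcal C\|\le\zeta^2$, and let $Z$ be a fresh standard Gaussian matrix otherwise. Given $\cK$, the blocks, $M$, $B$, $h$, the $V_r$, $\Xi$ and $w$, the map $\mathcal L$ is fixed and $W$ is standard Gaussian. So $Z$ is conditionally standard Gaussian. It follows that $\Xi,Z,w,\xi$ are independent standard Gaussian arrays, jointly independent of $\beta$.

\emph{Step 2: comparison with a bridge.} Let $e_r$ be the restriction of $\beta^\wk$ to $J_r$, scaled to unit norm. If the restriction vanishes, let $e_r$ be a fixed unit vector supported on $J_r$. Let $O$ be the matrix with orthonormal columns $e_1,\dots,e_L$, and put
\[
\Psi_0=\vartheta\big(I+O(\Lambda-I)O^\top\big)\Xi+\zeta Z .
\]
By \eqref{eq:chol}, given $\beta$, the columns of $\Psi_0$ are i.i.d.\ centered Gaussian with covariance
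\[
\Sigma_\circ=I-\theta_0\bar e\bar e^\top,\qquad\bar e=\frac1{\sqrt L}\sum_re_r,\qquad\theta_0=\frac{\vartheta^2L}{R}=\theta\,\frac{1-\zeta^2}{1+\zeta^2}.
\]
Let $f_r=G_r\one_r/\sqrt m$. By Lemma~\ref{lm:gauss}, $\widetilde\Psi-\Psi_0=\vartheta H\Xi$, where
\[
H=\sum_{r<s}c_r(f_sf_r^\top-e_se_r^\top)+\sum_r(1-\Lambda_{rr})e_re_r^\top+\sum_{r<s}\frac{c_r}{\mu m}G_s\Delta_{sr}G_r^\top .
\]
We claim that each of the three sums has Frobenius norm at most $\zeta$.

By the law of large numbers, the restriction of $\beta^\wk$ to $J_r$ has squared norm $(1+o_{\P}(1))m$. By \eqref{eq:support}, it lies within $a\sqrt{\omega k}$ of $G_r\one_r$. Hence
\[
\|f_r-e_r\|\le a\sqrt{\omega L/v}+o_{\P}(1)\le\zeta/(3L^2),
\]
and each term of the first sum has norm at most $\zeta/L^2$. The second sum is bounded in \eqref{eq:chol}. By \eqref{eq:G} and Lemma~\ref{lm:gauss}, each term of the third sum has norm at most $C_1\mu=\zeta/L^2$. This proves the claim.

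The matrix $H$ is independent of $\Xi$. So (F4) gives $\|\widetilde\Psi-\Psi_0\|_F\le(3\zeta+o_{\P}(1))\sqrt n$.

\emph{Step 3: the exact data.} Use the notation of Lemma~\ref{lm:cond} with $b=\beta^\wk$. If $\tau_b=0$, which has probability $o(1)$, draw $(X,y)$ afresh given $\beta$. Otherwise put $\Psi=\Sigma_b^{1/2}\Sigma_\circ^{-1/2}\Psi_0$, define $X$ by \eqref{eq:cond}, and set $y=X\beta^\st+\tau_bw$. By Step 1 and Lemma~\ref{lm:cond}, applied given $\beta$, the triple $(X,\beta,y)$ follows the working model.

The law of large numbers gives $\tau_b/\tau\to1$, $\|b\|^2/(n\tau_b^2)\to\theta$ and $\big\|b/\|b\|-\bar e\big\|\to0$, all in probability. Hence
\[
\|\Sigma_b^{1/2}-\Sigma_\circ^{1/2}\|_F\to\sqrt{1-\theta_0}-\sqrt{1-\theta}\le\sqrt{\theta-\theta_0}\le\sqrt2\,\zeta .
\]
The matrix $\Sigma_\circ^{-1/2}\Psi_0$ is standard Gaussian and independent of $\beta$. So (F4) gives $\|\Psi-\Psi_0\|_F\le(\sqrt2\zeta+o_{\P}(1))\sqrt n$.

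The vectors multiplying $\hat w^\top$ in \eqref{eq:cond} and \eqref{eq:output} differ in norm by at most
\[
\frac{|\langle b,\xi\rangle|}{\|b\|}+\frac{\|b\|}{\tau}\,\Big|\frac{\tau\|w\|}{\tau_b\sqrt n}-1\Big|=o_{\P}(\sqrt n).
\]
Adding the three errors gives $\|\tX-X\|_F\le5\zeta$. Finally,
\[
\|\ty-y\|\le5\zeta\|\beta^\st\|+|\tau-\tau_b|\,\|w\|\le6\zeta\sqrt k .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

\subsection{Part (a)}

\paragraph{The test.} Given a graph, compute $(\tX,\ty)$ and run the procedure on it. For each set $\widehat S$ on the path and each $r$, form $g=V_r^\top\one_{\widehat S}\in\R^{U_r}$. Let $T$ consist of the $\lceil\kappa\log N\rceil$ vertices with the largest $|g_i|$, or of all of $U_r$ if there are fewer. Declare that a clique is present if one of the resulting principal submatrices of $A$ has $\|A_T\|\ge N^{1/3}$.

\paragraph{Level.} In $G(N,1/2)$, Hoeffding's inequality and a $1/4$-net of the sphere give
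\[
\P(\|A_T\|\ge t)\le2\cdot9^{|T|}e^{-t^2/16}
\]
for each fixed $T$. There are $\exp(O(\sqrt N\log^2N))$ sets of size at most $\lceil\kappa\log N\rceil$. So with high probability none of them has $\|A_T\|\ge N^{1/3}$, and the level tends to zero.

\paragraph{Power.} Let $\mathcal E$ be the event of Lemma~\ref{lm:couple}. Suppose that $\mathcal E$ holds and that some $\widehat S$ on the path has $\tpp>u+\eta$ and $\fdp<1-\eta$, where $u=u^\star(\gamma+\eta)$. There are $(1+o_{\P}(1))k$ signals, of which $(u+o_{\P}(1))k$ are strong. Outside an event of probability $o(1)$, it follows that $|\widehat S|\le2k/\eta$ and that $\widehat S$ contains at least $\eta k/2$ weak signals. By \eqref{eq:support} and the Cauchy--Schwarz inequality,
\[
\sum_r\langle V_r^\top\one_{\widehat S},\one_r\rangle\ge\frac{\eta k}2-\sqrt{\frac{2k}\eta\cdot\omega k}\ge\frac{\eta k}4 .
\]
So for some $r$, the vector $g=V_r^\top\one_{\widehat S}$ has $\langle g,\one_r\rangle\ge\eta k/(4L)$. Also $\|g\|^2\le2C_0k^2/(\eta\kappa_r)$. Thus
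\[
\langle g,\one_r\rangle\ge c\sqrt\kappa\,\|g\|
\]
for a constant $c>0$. Outside $T$ we have $|g_i|\le\|g\|/\sqrt{\kappa\log N}$, so the clique vertices outside $T$ contribute $o(\sqrt\kappa\|g\|)$ to this inner product. Those inside $T$ contribute at most $\sqrt{|T\cap\cK|}\,\|g\|$. Hence $|T\cap\cK|\ge c^2\kappa/2$ for large $N$. Then $\|A_T\|\ge|T\cap\cK|-1>N^{1/3}$, and the test detects the clique.

\paragraph{Cost and precision.} For small $\epsilon_0$ we have $\sqrt p\le k\le N\le p$. Apart from the procedure, the test uses sampling, comparisons and linear algebra on matrices of dimension at most $p^2$. On $\mathcal E$, the only matrix square root it takes is that of $\zeta^2I-\mathcal C$, whose spectrum lies in $[\zeta^2/2,\zeta^2]$. With high probability all the arrays have polynomially bounded entries. Working with $O(\log p)$ bits therefore reproduces the discrete choices with high probability and changes $(\tX,\ty)$ by $o(1)$ in norm. The rounded output is still an $\eta$-perturbation, because $\eta=7\zeta$. The variables $M,h,\pi,\beta^\st$ do not depend on the graph, so by averaging they can be fixed in the circuit without reducing its advantage. The test is thus a circuit of size at most $p^{D+C}\le N^{2D+2C}$, with $C$ absolute.

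\paragraph{Conclusion.} As the perturbation in the theorem, take the rounded output when it is an $\eta$-perturbation, and $(X,y)$ otherwise. By Lemma~\ref{lm:pc}, the power of the test is at most $\eta/2+o(1)$. So \eqref{eq:fail} is violated with probability at most $\eta/2+\omega+o(1)\le\eta$. \qed

\subsection{Part (b)}

\begin{lemma}\label{lm:rip}
There is $K=K(\gamma)$ such that, for small $\epsilon$ and with high probability, $\|b\|/K\le\|Xb\|\le K\|b\|$ for all $b$ with at most $5k$ nonzero entries.
\end{lemma}
\begin{proof}
For small $\epsilon$ we have $5k\le n/2$. There are at most $e^{5k\ell}\le e^{3n/\gamma}$ supports of size $\lfloor5k\rfloor$. By (F1) and a union bound, the upper inequality holds with $K_1=2+\sqrt{8/\gamma}$.

Let $x\in(0,1)$. The unit sphere on each support has an $(x/K_1)$-net of size at most $(3K_1/x)^{n/2}$. For a fixed unit vector $b$, the lower tail of the $\chi^2_n$ law gives $\P(\|Xb\|\le2x)\le(4ex^2)^{n/2}$. The probability that this happens at some net point is at most $e^{3n/\gamma}(12eK_1x)^{n/2}$, which tends to zero if $x$ is small. When it happens at no net point, $\|Xb\|\ge x$ on all the spheres.
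\end{proof}

If $u^\star(\gamma)\le\eta$, the empty set proves (b). Assume from now on that $u^\star(\gamma)>\eta$.

\paragraph{The thresholds.} Consider finite sequences $a_0=\infty,a_1,\dots,a_d$ of positive numbers, none an atom of $|\Pi^\star|$, with $\gamma a_{t+1}^2>F(a_t)$ for all $t$. Let $\underline a$ be the infimum of their last terms. Suppose $\underline a>a^\star(\gamma)$. Then $\gamma\underline a^2>F(\underline a)$. Since $F$ is right-continuous, some sequence has $F(a_d)<\gamma\underline a^2$, and it can be extended by a term smaller than $\underline a$. This is a contradiction, so $\underline a\le a^\star(\gamma)$. We may therefore fix a sequence with
\[
\P(|\Pi^\star|>a_d)\ge u^\star(\gamma)-\eta/2>\eta/2 .
\]

\paragraph{The method.} Let $\mathsf H_x$ set to zero all entries of absolute value at most $x$. Iterate
\[
\widehat\beta^0=0,\qquad\widehat\beta^{t+1}=\mathsf H_{a_{t+1}}\big(\widehat\beta^t+\tX^\top(\ty-\tX\widehat\beta^t)\big),
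\]
and select the support of $\widehat\beta^d$. Put $\beta^t=\mathsf H_{a_t}(\beta)$ and $e^t=\widehat\beta^t-\beta^t$.

Call a quantity \emph{negligible} if, for every $x>0$, it is at most $x$ on all $\eta'$-perturbations with probability at least $1-x$, provided $\eta'$ and $\epsilon_0$ are small enough and $p$ is large. We show by induction that $\|e^t\|^2/k$ is negligible. The supports of $\widehat\beta^t$ and $\beta^t$ differ in at most $\|e^t\|^2/a_t^2$ places, so the case $t=d$ proves (b). The case $t=0$ is trivial.

\paragraph{The inductive step.} Apply Lemma~\ref{lm:cond}, given $\beta$, with $b=\beta-\beta^t$. It gives
\[
\beta^t+X^\top(y-X\beta^t)=\beta^t+\frac{\|w\|^2}n\,b+\tau'\Sigma_b^{1/2}\xi,\qquad\tau'=\frac{\tau_b\|w\|}{\sqrt n}.
\]
This vector lies within $o_{\P}(\sqrt k)$ of $\beta+\tau'\xi$, and $(\tau')^2\le(F(a_t)+o_{\P}(1))/(2\gamma\ell)$. When $\tau_b=0$, both statements hold with $\tau'=0$.

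With $E=\tX-X$, the vector that is actually thresholded exceeds the left side by
\[
e^t+\tX^\top\big(\ty-y-E\beta^t-\tX e^t\big)+E^\top(y-X\beta^t).
\]
By the inductive hypothesis, we may assume that $e^t$ has at most $5k$ nonzero entries. By Lemma~\ref{lm:rip}, any $\lfloor5k\rfloor$ columns of $\tX$ form a matrix of norm at most $K+\eta'$. So the thresholded vector equals $\beta+\tau'\xi+\delta$, where
\begin{equation}\label{eq:delta}
\max_{|T|\le5k}\|\delta_T\|^2/k\quad\text{is negligible.}
\end{equation}

Consider first the null coordinates. Choose $x\in(0,a_{t+1})$ with $\gamma(a_{t+1}-x)^2>F(a_t)$. A selected null coordinate belongs to
\[
T_1=\{j:\tau'|\xi_j|>a_{t+1}-x\}\quad\text{or}\quad T_2=\{j:|\delta_j|>x\}.
\]
With high probability, membership in $T_1$ requires $\xi_j^2>2(1+c)\ell$ for a constant $c>0$. The sum of $1+\xi_j^2$ over such $j$ has expectation $O(k\epsilon^{c/2})$. By \eqref{eq:delta}, $|T_2|/k$ is negligible. The squared error on the null coordinates is at most
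\[
2(\tau')^2\|\xi_{T_1}\|^2+2a_{t+1}^2|T_2|+2\|\delta_{T_1\cup T_2}\|^2,
\]
which is $k$ times a negligible quantity.

On the support $S$, put $\delta'=(\tau'\xi+\delta)_S$. Then $\|\delta'\|^2/k$ is negligible, by \eqref{eq:delta} and because $(\tau')^2=O(1/\ell)$. The error at $j\in S$ is at most $|\delta_j'|$, plus $a_{t+1}$ if exactly one of $\beta_j$ and $\beta_j+\delta_j'$ passes the threshold. For any $x>0$, the number of such crossings is at most
\[
\#\big\{j\in S:\big||\beta_j|-a_{t+1}\big|\le x\big\}+\|\delta'\|^2/x^2 .
\]
Since $a_{t+1}$ is not an atom of $|\Pi^\star|$ and $x$ is arbitrary, the number of crossings divided by $k$ is negligible. This completes the induction. \qed

\subsection{Proof of Corollary \ref{cor:exact}}\label{app:cor}

Let $\Omega=[\sqrt n\,X,\ \sqrt{n/k}\,y]$. Given $\beta$, its rows are i.i.d.\ centered Gaussian with covariance
\[
\Sigma=\begin{pmatrix}I&\beta/\sqrt k\\ \beta^\top/\sqrt k&\|\beta\|^2/k+\nu\end{pmatrix}.
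\]
With high probability $\|\beta\|^2\le2k$, and we consider only such $\beta$. Then $\Sigma-I$ has rank at most two, and the eigenvalues of $\Sigma$ lie between two positive constants that depend only on $\nu$.

Let $t\le\eta/3$ be a small constant. Form a new procedure that replaces its input $\Omega$ by $\sqrt{1-t}\,\Omega+\sqrt t\,\Omega'$, with $\Omega'$ a fresh standard Gaussian matrix, and then runs the given procedure. Up to an error $o(1)$ in total variation, this has cost $p^{D_1}$, with $D_1$ depending only on $D$. Apply Theorem~\ref{thm:main}(a) with $(t,D_1)$ in place of $(\eta,D)$, and let $\widetilde\Omega$ be the resulting perturbed data. Then $\|\widetilde\Omega-\Omega\|_F^2\le2t^2n$.

Let $\mathcal F$ be the event \eqref{eq:fail}. Given $\beta$, let $\P_0$, $\P_1$ and $\P_2$ refer to the original procedure on $\Omega$, the new procedure on $\Omega$, and the new procedure on $\widetilde\Omega$. Suppose $\beta$ is such that $\P_0(\mathcal F)<e^{-cn}$.

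Smoothing changes the covariance of the rows to $(1-t)\Sigma+tI$. The likelihood ratio has second moment
\[
\det\big(I-t^2(\Sigma^{-1}-I)^2\big)^{-n/2}\le e^{Ct^2n},\qquad C=C(\nu).
\]
By the Cauchy--Schwarz inequality, $\P_1(\mathcal F)\le e^{-cn/4}$ if $t$ is small. By joint convexity of relative entropy, $\mathrm{KL}(\P_2\|\P_1)\le2t^2n/(2t)=tn$. The data processing inequality now gives, for small $t$,
\[
\P_2(\mathcal F)\le\frac{tn+\log2}{cn/4}\le\frac12 .
\]
On the other hand, the event \eqref{eq:fail} with $t$ in place of $\eta$ implies $\mathcal F$. So Theorem~\ref{thm:main}(a) shows that the average of $\P_2(\mathcal F)$ over $\beta$ is at least $1-t-o(1)$. Hence such $\beta$ have probability at most $2t+o(1)<\eta$. \qed

We also justify the sentence that follows the corollary. By Markov's inequality, with probability at least $1-2\eta$ over $\beta$, the event in Theorem~\ref{thm:main}(b) has conditional probability at least $1/2$. By Gaussian concentration, $\Omega$ then lies within Frobenius distance $\eta'\sqrt n$ of that event with conditional probability at least $1-\exp(-(\eta')^2n/(2\|\Sigma\|))$. Such data are an $\eta'$-perturbation of data in the event, so the method succeeds on them.

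\section{Proof of Theorem \ref{thm:l0}}

Let $\widehat\beta$ be a minimizer, and take $\eta'\le1/(2K)$ with $K$ as in Lemma~\ref{lm:rip}. With high probability $\beta$ is feasible, $\|\beta\|\le2\sqrt k$, and $\|z\|\le2\sqrt{\nu k}$. The difference $\widehat\beta-\beta$ then has at most $5k$ nonzero entries, so
\[
\frac{\|\widehat\beta-\beta\|}{2K}\le\|\tX(\widehat\beta-\beta)\|\le2\|\ty-\tX\beta\|\le(4\sqrt\nu+6\eta')\sqrt k .
\]
Choose $x>0$ with $\P(|\Pi^\star|\le x)\le\eta/8$. The number of missed signals is at most
\[
(\eta/8+o_{\P}(1))k+\|\widehat\beta-\beta\|^2/x^2 .
\]
If $\nu_0$ and $\eta'$ are small, this is at most $\eta k/4$ with high probability. The selected set then contains at least $(1-\eta/4-o_{\P}(1))k$ signals and has at most $(1+\eta/4)k$ elements. Hence $\tpp\ge1-\eta$ and $\fdp\le\eta$. \qed

\end{document}
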